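\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\allowdisplaybreaks

\begin{document}

\title[A restart scheme for the flame propagation problem]
{A restart scheme for the flame propagation problem: relaxed flows and weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

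\begin{abstract}
We prove that the flame propagation problem of Caffarelli and V\'azquez has a global weak solution for every nonnegative, compactly supported Lipschitz initial datum, in every dimension. Heat is absorbed at unit rate on the reduced boundary of the fresh region and nowhere else, so there are no two-sided fronts and no degenerate terms. The solutions form an order-preserving semigroup and satisfy a local energy inequality. The result extends to uniformly elliptic quasilinear diffusions, with the fresh region understood as the support of the solution. The proof is a selection argument: we approximate the flow from above, and restart it at every time from the phase of least energy.

\vspace{5pt}
\noindent\textbf{Mathematical Subject Classification (MSC) 2020:}
35R35, 35B25, 35K59, 35D30, 80A25.
\end{abstract}

\maketitle

\section{Introduction}

The flame propagation problem describes a thin premixed flame which separates a fresh mixture from burnt gas~\cite{BL}. The unknown $u\ge0$ is a normalized temperature deficit, positive in the fresh region, and it solves
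\begin{equation}\label{eq:flame}
\partial_tu=\Delta u\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\},\qquad u(\cdot,0)=f.
\end{equation}
This problem is the formal limit, for high activation energy, of
\begin{equation}\label{eq:reaction}
\partial_tu=\Delta u-\beta_\eps(u),\qquad \beta_\eps(s)=\tfrac1\eps\beta\big(\tfrac s\eps\big),
\end{equation}
where $\beta\ge0$ is supported in $[0,1]$ and has integral $\frac12$. Fronts may collide and fresh regions may burn out, so classical solutions are in general only local in time. Caffarelli and V\'azquez~\cite{CV} therefore introduced a weak formulation. Written for sets of finite perimeter, it reads
\begin{equation}\label{eq:CV}
\Delta u-\partial_tu=\Hd\llcorner\partial^*\{u(t)>0\}\dt .
\end{equation}

It is shown in~\cite{CV} that solutions of~\eqref{eq:reaction} converge along subsequences. The limit is proved there to be a weak solution under a strict superharmonicity assumption on $f$, which makes $u$ decrease in time. Radial and convex configurations are treated in~\cite{GHV,DL}, and viscosity solutions in~\cite{CLW,Kim}. Uniqueness fails in general~\cite{PY}. For general data, the closest result that we know is due to Weiss~\cite{Weiss} (see also~\cite{AW}). He proved that every limit of~\eqref{eq:reaction} is a solution in the sense of domain variations. This notion involves a second unknown $\chi\ge\one_{\{u>0\}}$, the limit of the reaction energy. He also split $\Delta u-\partial_tu$ into three parts: the surface measure on the regular front, a term on two-sided fronts where $u$ behaves like $\theta|x\cdot\omega|$, and a remainder on degenerate points. In the stationary case, Kriventsov and Weiss~\cite{KW} identified $\chi$ and controlled the degenerate points by a frequency formula. Two-sided fronts, however, do occur: for $0<\theta\le1$ the function $\theta|x_1|$ is a limit of stationary solutions of~\eqref{eq:reaction}. To our knowledge, the existence of a solution of~\eqref{eq:CV} for general data has remained open.

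In this paper we construct such a solution. We work with the more general equation
\begin{equation}\label{eq:eps}
\partial_tu=\dv A(\nabla u)-\beta_\eps(u),\qquad A=D\Phi,
\end{equation}
where $\Phi$ is uniformly convex. The heat equation corresponds to $\Phi(p)=\frac12|p|^2$. The limits of~\eqref{eq:eps} dissipate the energy
\begin{equation}\label{eq:energy}
\mathcal E(u,\chi):=\int_{\R^d}\Phi(\nabla u)+\tfrac12\chi\dx ,
\end{equation}
in which $\chi$ plays the role of a phase field.

Our first main result (cf.~Theorem~\ref{theo:selection}) selects an order-preserving semigroup of relaxed solutions whose phase is $\chi(t)=\one_{\supp u(t)}$. The aim of removing an energy defect by selection comes from the work of Kubin and Marveggio~\cite{KM} on the Verigin problem, which builds on Sch\"atzle~\cite{Schaetzle} and Luckhaus~\cite{Luckhaus}. They do not try to exclude an energy defect for all approximations. Instead, they restart the phase field, when necessary, from a global minimizer of the energy at frozen density. This gives an almost-minimizing property, which replaces the energy convergence hypothesis of~\cite{LS}. Our scheme also restarts, from the minimizer of~\eqref{eq:energy} at frozen $u$. In~\cite{KM} the number of restarts is bounded. Here we must restart at every time, and the comparison principle shows that this process stabilizes.

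Repeated restarts were also used by Ilmanen~\cite{Ilmanen} to remove hidden boundaries from mean curvature flow, assuming that the underlying evolution is unique. For related results with generic or non-fattening data, see~\cite{LU,ADMS}. We make no assumption of this kind.

Our second main result (cf.~Theorem~\ref{theo:weak}) states that the selected solutions satisfy
\[
\dv A(\nabla u)-\partial_tu=\sigma(\nu)\,\Hd\llcorner\partial^*\supp u(t)\dt ,
\]
with the absorption rate $\sigma(\nu)$ of a planar front. For the heat equation we have $\sigma=1$, and we prove that $\supp u(t)$ and $\{u(t)>0\}$ differ by a null set for almost every $t$. This gives~\eqref{eq:CV}.

A key point is that two-sided fronts carry no energy, so restarts alone cannot detect them. We exclude them by approximating from above, a device familiar from the level-set theory of fronts~\cite{BSS}. By translation invariance, the approximations are positive on the whole of $\supp u(t)$. The Gauss--Green formula then bounds the heat flux out of any subset of $\supp u(t)$ by its perimeter. This bound survives concatenations and decreasing limits, and our selection uses no other operations.

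The paper is organized as follows. In Section~\ref{sec:relaxed} we introduce relaxed solutions, study the diffuse model (cf.~Section~\ref{sec:diffuse}), prove compactness (cf.~Section~\ref{sec:compactness}), and carry out the selection (cf.~Section~\ref{sec:selection}). In Section~\ref{sec:weak} we locate the absorption measure (cf.~Section~\ref{sec:concentration}), compute its density (cf.~Section~\ref{sec:density}), and treat the heat equation (cf.~Section~\ref{sec:heat}). Appendix~\ref{app:A} contains the uniform bounds for~\eqref{eq:eps}, and Appendix~\ref{app:B} lists the classical facts that we use.

\medskip
\paragraph{\bfseries Notation}
Let $d\ge1$ and $Q:=\R^d\times(0,\infty)$. We write $u(t)=u(\cdot,t)$, and $F(t)$ for the time slices of a set $F\subset Q$. The operators $\nabla$ and $\dv$ act on $x$ only, and $(\nabla\xi)_{ij}=\partial_j\xi_i$. For a set $E$ of finite perimeter $P(E)$, we denote by $\partial^*E$ the reduced boundary and by $\nu$ the outer normal. Supports are closed, and
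\[
K_u:=\{(x,t)\in Q:\ x\in\supp u(t)\},
\]
which is a Borel set if $u$ is continuous. Double integrals without a domain are over $Q$. Repeated indices are summed.

\section{Existence of relaxed solutions with minimal phase}\label{sec:relaxed}

Let $\Phi\in C^\infty(\R^d)$ satisfy $\Phi(0)=0$, $D\Phi(0)=0$ and, for some $\Lambda\ge1$,
\begin{equation}\label{eq:Phi}
\Lambda^{-1}\operatorname{Id}\le D^2\Phi(p)\le\Lambda\operatorname{Id},\qquad |p|\,|D^3\Phi(p)|\le\Lambda\qquad\text{for all }p\in\R^d .
\end{equation}
In particular $A=D\Phi$ satisfies $|A(p)|\le\Lambda|p|$. We fix $\beta\in C^\infty(\R)$, positive on $(0,1)$ and zero elsewhere, with $\int\beta=\frac12$.

Let $X$ be the set of nonnegative, compactly supported Lipschitz functions on $\R^d$. With $\kappa:=\Lambda^{-1/2}$, we set
\[
X_{L,R}:=\{f\in X:\ |\nabla f|\le L,\ f(x)\le\kappa(R-|x|)_+\}.
\]
We always assume $L\ge L_*$, where $L_*$ is the constant of Lemma~\ref{lem:bounds}. Every $f\in X$ belongs to one of these classes. For a pair $(u,\chi)$ we define
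\[
e:=\Phi(\nabla u)+\tfrac12\chi,\qquad \mathbb T:=e\operatorname{Id}-\nabla u\otimes A(\nabla u),
\]
\[
\D_\tau(u,\chi;\varphi):=\int_0^\tau\!\!\int_{\R^d}\varphi|\partial_tu|^2+\partial_tu\,A(\nabla u)\cdot\nabla\varphi-e\,\partial_t\varphi\dx\dt .
\]
For $f\in X$, the unique minimizer of $\mathcal E(f,\cdot)$ among the phases $\psi\ge\one_{\supp f}$ is $\one_{\supp f}$. We denote its energy density by
\[
e_f:=\Phi(\nabla f)+\tfrac12\one_{\supp f}.
\]

\begin{definition}[Relaxed solution]\label{def:relaxed}
Let $u\in C(\overline Q)$ with $\partial_tu\in L^2(Q)$ and $u(t)\in X_{L,R}$ for all $t\ge0$. Let $\chi\colon Q\to[0,1]$ be measurable and vanish for $|x|>R$. We call $u$ a \emph{relaxed solution} in $X_{L,R}$, with phase $\chi$, if the following properties hold.
\begin{itemize}
\item[i)] The distribution $\mu:=\dv A(\nabla u)-\partial_tu$ is a nonnegative Radon measure on $Q$. It vanishes on $\{u>0\}$, and $|\nabla\chi|\le2L\mu$.
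\item[ii)] For all $\xi\in C^1_c(Q;\R^d)$,
\begin{equation}\label{eq:inner}
\iint\mathbb T:\nabla\xi\dx\dt=\iint\partial_tu\,\nabla u\cdot\xi\dx\dt .
\end{equation}
\item[iii)] For all $\tau>0$ and all nonnegative $\varphi\in C_c^1(\R^d\times[0,\tau])$,
\begin{equation}\label{eq:local}
\int_{\R^d}\varphi(\tau)\,e_{u(\tau)}\dx+\D_\tau(u,\chi;\varphi)\le\int_{\R^d}\varphi(0)\,e_{u(0)}\dx .
\end{equation}
\item[iv)] $\chi=1$ almost everywhere on $K_u$.
\item[v)] If $F\subset K_u$ is a Borel set with $\int_0^\infty P(F(t))\dt<\infty$, then for all $\varphi\in C^1_c(Q)$
\begin{equation}\label{eq:flux}
\Big|\iint_FA(\nabla u)\cdot\nabla\varphi+\varphi\,\partial_tu\dx\dt\Big|\le\Lambda L\int_0^\infty\!\!\int_{\partial^*F(t)}|\varphi|\dd\Hd\dt .
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}[Selection of the minimal phase]\label{theo:selection}
There exist maps $\T_t\colon X\to X$, $t\ge0$, with
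\[
\T_0f=f,\qquad \T_{s+t}=\T_s\T_t,\qquad f\le g\ \Longrightarrow\ \T_tf\le\T_tg,
\]
such that for every $f\in X_{L,R}$ the function $u(t)=\T_tf$ is a relaxed solution in $X_{L,R}$ with phase $\chi=\one_{K_u}$.
\end{theorem}

\begin{remark}\label{rk:unique}
The phase of a relaxed solution is determined by $u$. Indeed, \eqref{eq:inner} determines $\nabla\chi$, and $\chi$ vanishes for large $|x|$.
\end{remark}

\begin{remark}\label{rk:test}
Since $u$ and $\chi$ vanish for $|x|>R$, test functions need not have compact support in $x$. The choice $\varphi\equiv1$ in~\eqref{eq:local} bounds $\|\partial_tu\|_{L^2(Q)}$ in terms of $L$ and $R$. By mollification, the identity
\begin{equation}\label{eq:mu}
\int\varphi\dd\mu=-\iint A(\nabla u)\cdot\nabla\varphi+\varphi\,\partial_tu\dx\dt
\end{equation}
holds for all $\varphi\in C_c(Q)$ that are Lipschitz in $x$, uniformly in $t$.
\end{remark}

\subsection{The diffuse-interface model}\label{sec:diffuse}
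Set $\Gamma(s):=2\int_0^s\beta$, and let $b\colon\R\to(0,\infty)$ solve
\[
b'=\kappa\sqrt{\Gamma(b)},\qquad b(0)=1.
\]
Then $\Lambda b''=\beta(b)$, $b(s)=1+\kappa s$ for $s\ge0$, and $b(s)\to0$ as $s\to-\infty$. Let $\rho_\eps$ be a standard mollifier supported in $\overline B_\eps$. The next lemma is proved in Appendix~\ref{app:A}.

\begin{lemma}[Uniform bounds]\label{lem:bounds}
There exist $L_*>0$ and, for each $\eps\in(0,1)$, a map $X\ni f\mapsto f^\eps\in C^\infty_c(\R^d)$ with the following properties.
\begin{itemize}
\item[(a)] The map preserves order and commutes with translations. Moreover, $0\le f^\eps\le f*\rho_\eps$. As $\eps\downarrow0$, we have $f^\eps\to f$ uniformly and $\nabla f^\eps\to\nabla f$ almost everywhere.
\item[(b)] If $f\in X_{L,R}$, the solution $u^\eps$ of~\eqref{eq:eps} with initial datum $f^\eps$ satisfies
\begin{equation}\label{eq:bounds}
|\nabla u^\eps|\le L,\qquad 0\le u^\eps(x,t)\le\eps\,b\Big(\frac{R+\eps-|x|}{\eps}\Big)\qquad\text{on }\overline Q .
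\end{equation}
\end{itemize}
\end{lemma}

We write $S^\eps_tf:=u^\eps(t)$ and set $\chi^\eps:=\Gamma(u^\eps/\eps)$ and $\mu^\eps:=\beta_\eps(u^\eps)$. Then $\mu^\eps$ vanishes on $\{u^\eps>\eps\}$, and $\nabla\chi^\eps=2\mu^\eps\nabla u^\eps$. Multiplying~\eqref{eq:eps} by $\xi\cdot\nabla u^\eps$ shows that $(u^\eps,\chi^\eps)$ satisfies~\eqref{eq:inner}. Multiplying by $\varphi\,\partial_tu^\eps$ gives
\begin{equation}\label{eq:localeps}
\int_{\R^d}\varphi(\tau)e^\eps(\tau)\dx+\D_\tau(u^\eps,\chi^\eps;\varphi)=\int_{\R^d}\varphi(0)e^\eps(0)\dx ,
\end{equation}
where $e^\eps=\Phi(\nabla u^\eps)+\frac12\chi^\eps$. Taking $\varphi=\zeta(x)^2$ and using Young's inequality, we see that $\partial_tu^\eps$ is bounded in $L^2_{\rm loc}(\overline Q)$, uniformly in $\eps$.

\subsection{Compactness}\label{sec:compactness}

\begin{lemma}\label{lem:compact}
Let $L_k\to L$ and $0\le\eps_k\to0$. Let $u_k\in C(\overline Q)$ be nonnegative and locally uniformly bounded, with $|\nabla u_k|\le L_k$ and with $\partial_tu_k$ bounded in $L^2_{\rm loc}(\overline Q)$. Let $0\le\chi_k\le1$. Assume that $(u_k,\chi_k)$ satisfies~\eqref{eq:inner}, and that $\mu_k:=\dv A(\nabla u_k)-\partial_tu_k$ is a nonnegative measure with
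\[
\mu_k(\{u_k>\eps_k\})=0,\qquad|\nabla\chi_k|\le2L_k\mu_k .
\]
Then, along a subsequence, $u_k\to u$ locally uniformly in $\overline Q$, $\chi_k\rightharpoonup\chi$ weakly-$*$ in $L^\infty(Q)$, and
\[
\nabla u_k\to\nabla u,\qquad\partial_tu_k\rightharpoonup\partial_tu\qquad\text{in }L^2_{\rm loc}(\overline Q).
\]
The pair $(u,\chi)$ satisfies i) and ii) of Definition~\ref{def:relaxed}. For $\tau$ and $\varphi$ as in iii), the quantity
\begin{equation}\label{eq:lsc}
\int_{\R^d}\varphi(\tau)\Phi(\nabla u(\tau))\dx+\D_\tau(u,\chi;\varphi)
\end{equation}
is lower semicontinuous along the subsequence.
\end{lemma}

\begin{proof}
The functions $u_k$ are Lipschitz in $x$ and $\frac12$-H\"older in $t$ with values in $L^2_{\rm loc}$, uniformly in $k$. Hence they are locally equicontinuous. This gives all the convergences except the strong convergence of the gradients.

By~\eqref{eq:mu}, the measures $\mu_k$ are locally bounded. Let $0\le\zeta\in C^1_c(Q)$ and test~\eqref{eq:mu} with $\zeta(u_k-u)$. We obtain
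\begin{align*}
&\iint\zeta A(\nabla u_k)\cdot\nabla(u_k-u)\\
&\quad=-\iint(u_k-u)\big(A(\nabla u_k)\cdot\nabla\zeta+\zeta\partial_tu_k\big)-\int\zeta(u_k-u)\dd\mu_k\longrightarrow0 .
\end{align*}
Weak convergence gives $\iint\zeta A(\nabla u)\cdot\nabla(u_k-u)\to0$. Subtracting and using~\eqref{eq:Phi}, we find $\iint\zeta|\nabla u_k-\nabla u|^2\to0$. Since the gradients are bounded, they converge in $L^2_{\rm loc}(\overline Q)$.

We can now pass to the limit in~\eqref{eq:inner} and in~\eqref{eq:mu}. In particular $\mu_k\rightharpoonup\mu$ as measures, and $|\nabla\chi|\le2L\mu$. On a compact subset of $\{u>0\}$ we have $u_k>\eps_k$ for large $k$, so $\mu$ vanishes on $\{u>0\}$. Finally, in~\eqref{eq:lsc} the terms containing $\Phi(\nabla u(\tau))$ and $|\partial_tu|^2$ are weakly lower semicontinuous by convexity, and the other terms converge.
\end{proof}

The class of relaxed solutions is closed under the two operations needed for the selection.

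\begin{lemma}\label{lem:closed}
Fix $L$ and $R$, and consider relaxed solutions in $X_{L,R}$.
\begin{itemize}
\item[(a)] If $u$ and $v$ are relaxed solutions and $v(0)=u(t_0)$, then the function equal to $u(t)$ for $t\le t_0$ and to $v(t-t_0)$ for $t>t_0$ is a relaxed solution.
\item[(b)] Let $\mathcal G$ be a nonempty family of relaxed solutions with the same initial datum. If any two elements of $\mathcal G$ have a common lower bound in $\mathcal G$, then the pointwise infimum of $\mathcal G$ is a relaxed solution.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We concatenate the phases in the same way. The new function is continuous and its time derivative is in $L^2(Q)$. Write $\mu$ in the form~\eqref{eq:mu}. Then i), ii), iv) and v) involve no time derivative of a test function, so they can be checked separately on $(0,t_0)$ and $(t_0,\infty)$. For iii) with $\tau>t_0$, we add the inequalities for $u$ on $[0,t_0]$ and for $v$ on $[0,\tau-t_0]$.

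(b) By Remark~\ref{rk:test} the family is equicontinuous, so its infimum $u$ is continuous. Since $\mathcal G$ is directed, it contains a decreasing sequence $u_k$ which converges to $u$ on a countable dense set, and hence locally uniformly. Lemma~\ref{lem:compact} provides a phase $\chi$ satisfying i) and ii). Since $u\le u_k$, we have
\[
\supp u(t)\subset\supp u_k(t)\qquad\text{for every }t\ge0 .
\]
This gives iv). Together with the lower semicontinuity of~\eqref{eq:lsc}, it gives iii). It also shows that every set $F$ admissible in v) for $u$ is admissible for $u_k$, and~\eqref{eq:flux} passes to the limit.
\end{proof}

\subsection{Selection and minimality of the phase}\label{sec:selection}
Let $\mathcal M$ be the set of all families $\T=(\T_t)_{t\ge0}$ of maps $X\to X$ with the following properties.
\begin{itemize}
\item[(M1)] If $f\in X_{L,R}$, then $t\mapsto\T_tf$ is a relaxed solution in $X_{L,R}$ with initial datum $f$.
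\item[(M2)] If $f\le g$, then $\T_tf\le\T_tg$ for all $t\ge0$.
\item[(M3)] $\T_s\T_tf\le\T_{s+t}f$ for all $s,t\ge0$ and $f\in X$.
\end{itemize}
Property (M3) says that a restart can only lower the solution. We order $\mathcal M$ pointwise. The proof of Theorem~\ref{theo:selection} has four steps.
\begin{itemize}
\item[\textit{(i)}] Approximating from above, we show that $\mathcal M$ is nonempty.
\item[\textit{(ii)}] Restarting an element of $\mathcal M$ at more and more times gives a smaller element of $\mathcal M$.
\item[\textit{(iii)}] A minimal element of $\mathcal M$ is unchanged by restarts.
\item[\textit{(iv)}] For such an element, the phase minimizes the energy at almost every time.
\end{itemize}

\smallskip
\paragraph{\textit{i) Approximation from above.}}
Fix a sequence $\eps_n\downarrow0$ and a free ultrafilter $\mathcal U$ on $\mathbb N$. For $g\in X$, the sequence $S^{\eps_n}g$ is relatively compact for locally uniform convergence on $\overline Q$. We set
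\[
S_tg:=\lim_{n\to\mathcal U}S_t^{\eps_n}g .
\]
The ultrafilter serves only to choose the limits consistently for all data. By Lemma~\ref{lem:bounds}(a) and the comparison principle, $S_t$ preserves order and commutes with translations.

Let $g\in X_{L,R}$ and $v(t)=S_tg$. By~\eqref{eq:bounds}, $v(t)\in X_{L,R}$ for all $t$. The function $v$ is the limit of $S^{\eps_n}g$ along an ordinary subsequence. Hence Lemma~\ref{lem:compact} provides a phase $\psi$ such that $(v,\psi)$ satisfies i) and ii). We have $\chi^{\eps_n}\to1$ pointwise on $\{v>0\}$, and $\chi^{\eps_n}\to0$ for $|x|>R$ by~\eqref{eq:bounds}. Thus
\begin{equation}\label{eq:psi}
\psi=1\ \text{ a.e. on }\{v>0\},\qquad\psi=0\ \text{ for }|x|>R .
\end{equation}
At time $0$, the function $\chi^{\eps_n}$ vanishes outside the $\eps_n$-neighborhood of $\supp g$. Passing to the limit in~\eqref{eq:localeps}, we obtain
\begin{equation}\label{eq:localS}
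\int_{\R^d}\varphi(\tau)\Big(\Phi(\nabla v(\tau))+\tfrac12\one_{\{v(\tau)>0\}}\Big)\dx+\D_\tau(v,\psi;\varphi)\le\int_{\R^d}\varphi(0)\,e_g\dx .
\end{equation}
By i) and (B1), $v$ is smooth in $Q\cap\{v>0\}$ and solves $\partial_tv=\dv A(\nabla v)$ there.

For $f,g\in X$, we write $g\succ f$ if $g>f$ on $\supp f$. We define
\[
\T^0_tf:=\inf\{S_tg:\ g\in X,\ g\succ f\}.
\]

\begin{proposition}\label{prop:above}
The family $\T^0$ belongs to $\mathcal M$.
\end{proposition}

\begin{proof}
Let $f\in X_{L,R}$ and $u(t):=\T^0_tf$. Set
\begin{equation}\label{eq:fk}
f_k:=f+k^{-2}\big(1-k\operatorname{dist}(\cdot,\supp f)\big)_+ ,
\end{equation}
with $f_k:=0$ if $f=0$. The sequence $f_k$ is decreasing, $f_k\succ f$, and $f_k\in X_{L_k,R_k}$ with $L_k\to L$ and $R_k\to R$. Moreover, $e_{f_k}\to e_f$ boundedly and almost everywhere. If $g\succ f$, then $g-f$ has a positive lower bound near $\supp f$, so $g\succ f_k$ for large $k$. Hence $u$ is the decreasing limit of $v_k(t):=S_tf_k$. In particular $u(0)=f$ and $u(t)\in X_{L,R}$.

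\smallskip\noindent\emph{Step 1 (Positivity on the support).} We claim that
\begin{equation}\label{eq:positive}
g\succ f\quad\Longrightarrow\quad S_tg>0\ \text{ on }\supp u(t),\ \text{ for every }t\ge0 .
\end{equation}
Since $\supp f$ is compact, there is $\eta>0$ such that $g(\cdot+y)\succ f$ for $|y|<\eta$. As $S_t$ commutes with translations,
\[
S_tg(x+y)\ge u(x,t)\qquad\text{for all }x\in\R^d,\ |y|<\eta .
\]
Given $z\in\supp u(t)$, choose $x$ with $|x-z|<\eta$ and $u(x,t)>0$, and take $y=z-x$. This proves~\eqref{eq:positive}.

\smallskip\noindent\emph{Step 2 (Proof of (M1)).} By~\eqref{eq:localS}, $\partial_tv_k$ is bounded in $L^2(Q)$. Lemma~\ref{lem:compact} provides a phase $\chi$ for $u$ which satisfies i) and ii) and vanishes for $|x|>R$. By~\eqref{eq:positive},
\[
\supp u(t)\subset\{v_k(t)>0\}\qquad\text{for all }k\text{ and }t .
\]
Therefore~\eqref{eq:psi} gives iv), and~\eqref{eq:localS} gives iii).

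Let $F$ and $\varphi$ be as in v). For almost every $t$, the set $F(t)$ has finite perimeter and lies in a compact subset of $\{v_k(t)>0\}$, where $v_k$ is a smooth solution. The Gauss--Green formula yields
\[
\int_{F(t)}A(\nabla v_k)\cdot\nabla\varphi+\varphi\,\partial_tv_k\dx=\int_{\partial^*F(t)}\varphi\,A(\nabla v_k)\cdot\nu\dd\Hd .
\]
Since $|A(\nabla v_k)|\le\Lambda L_k$, we obtain~\eqref{eq:flux} by integrating in $t$ and letting $k\to\infty$.

\smallskip\noindent\emph{Step 3 (Strict order).} We claim that
\begin{equation}\label{eq:strict}
g\succ f\quad\Longrightarrow\quad S_tg\succ u(t)\ \text{ for every }t\ge0 .
\end{equation}
Let $v(t)=S_tg\ge u(t)$. In view of~\eqref{eq:positive}, it suffices to exclude that $v(x_0,t)=u(x_0,t)>0$ for some $x_0$ and some $t>0$. Suppose that this happens. In $Q\cap\{u>0\}$ both functions are smooth solutions of the same equation, so $v-u\ge0$ solves a linear uniformly parabolic equation there. By the strong maximum principle (B2), $v(t)=u(t)$ on the connected component of $\{u(t)>0\}$ containing $x_0$. This component is bounded, so it has a boundary point $x_1$. Then $x_1\in\supp u(t)$ and $v(x_1,t)=u(x_1,t)=0$, which contradicts~\eqref{eq:positive}.

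\smallskip\noindent\emph{Step 4 (Proof of (M2) and (M3)).} If $f\le f'$, then $g\succ f'$ implies $g\succ f$. This gives (M2).

Fix $s,t\ge0$ and $g\succ f$. By~\eqref{eq:strict} and the construction~\eqref{eq:fk}, applied to $u(t)$, there is $h\in X$ with $S_tg\succ h\succ u(t)$. The functions $h^{\eps_n}$ converge uniformly to $h$ and vanish outside the $\eps_n$-neighborhood of $\supp h$. The functions $S_t^{\eps_n}g$ are nonnegative and converge to $S_tg$ locally uniformly along $\mathcal U$. Hence
\[
h^{\eps_n}\le S^{\eps_n}_tg\quad\text{on }\R^d
\]
for a set of indices belonging to $\mathcal U$. For these indices, the comparison principle for~\eqref{eq:eps} gives $S^{\eps_n}_sh\le S^{\eps_n}_{s+t}g$. Therefore
\[
\T^0_s\T^0_tf\le S_sh\le S_{s+t}g .
\]
Taking the infimum over $g$ proves (M3).
\end{proof}

\smallskip
\paragraph{\textit{ii) Restart mechanism.}}
Let $\T\in\mathcal M$ and let $\pi=\{t_1<\dots<t_N\}\subset(0,\infty)$ be a finite set, possibly empty. With $t_0:=0$ and $t_{N+1}:=\infty$, we define the restarted flow by
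\[
\T^\pi_tf:=\T_{t-t_j}\T_{t_j-t_{j-1}}\cdots\T_{t_1}f\qquad\text{for }t_j\le t<t_{j+1}.
\]
At each time $t_j$ the function $u$ is kept and the old phase is discarded. By~\eqref{eq:local}, the evolution then continues from the energy of the minimizing phase $\one_{\supp u(t_j)}$. We set
\[
\widehat\T_tf:=\inf_\pi\T^\pi_tf .
\]

\begin{lemma}\label{lem:restart}
We have $\widehat\T\in\mathcal M$, and $\widehat\T_{s+t}f\le\T_s\T_tf\le\T_{s+t}f$ for all $s,t\ge0$ and $f\in X$.
\end{lemma}

\begin{proof}
The inequalities follow from the choice $\pi=\{t\}$ (or $\pi=\emptyset$ if $t=0$) and from (M3).

By Lemma~\ref{lem:closed}(a), each $\T^\pi$ satisfies (M1). It also satisfies (M2). If a point is added to $\pi$, one factor $\T_{a+a'}$ is replaced by $\T_a\T_{a'}$. By (M3) and (M2), this can only lower the result. Thus $\pi\subset\pi'$ implies $\T^{\pi'}\le\T^\pi$, and the family $(\T^\pi f)_\pi$ is directed. By Lemma~\ref{lem:closed}(b), $\widehat\T$ satisfies (M1), and (M2) passes to the infimum.

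To prove (M3), we may assume $t>0$ and consider only sets $\pi$ containing $t$. With $\pi':=(\pi-t)\cap(0,\infty)$, we have
\[
\T^\pi_{s+t}f=\T^{\pi'}_s\T^\pi_tf\ge\T^{\pi'}_s\widehat\T_tf\ge\widehat\T_s\widehat\T_tf .
\]
Taking the infimum over $\pi$ concludes the proof.
\end{proof}

\smallskip
\paragraph{\textit{iii) Invariance under restarts.}}
Let $(\T^i)_i$ be a nonempty chain in $\mathcal M$, and let $\T'$ be its pointwise infimum. Then $\T'$ satisfies (M1) by Lemma~\ref{lem:closed}(b), and it satisfies (M2). Moreover,
\[
\T'_s\T'_tf\le\T^i_s\T^i_tf\le\T^i_{s+t}f\qquad\text{for every }i,
\]
which gives (M3). By Proposition~\ref{prop:above} and Zorn's lemma, $\mathcal M$ has a minimal element, which we denote by $\T$ from now on. Lemma~\ref{lem:restart} forces $\widehat\T=\T$, and therefore
\begin{equation}\label{eq:semigroup}
\T_{s+t}=\T_s\T_t\qquad\text{for all }s,t\ge0 .
\end{equation}

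\smallskip
\paragraph{\textit{iv) Phase minimizing property.}}
Let $u(t)=\T_tf$, with phase $\chi$, and fix $t_0\ge0$. By~\eqref{eq:semigroup} and (M1), $u(t_0+\cdot)$ is a relaxed solution. By the argument of Remark~\ref{rk:unique}, its phase is $\chi(t_0+\cdot)$. We apply~\eqref{eq:local} to this solution with $\tau=h$ and $\varphi=1-t/h$. Dropping the dissipation, we obtain the almost-minimizing property
\begin{equation}\label{eq:almostmin}
\frac1h\int_{t_0}^{t_0+h}\mathcal E(u(t),\chi(t))\dt\le\mathcal E\big(u(t_0),\one_{\supp u(t_0)}\big)\qquad\text{for all }h>0 .
\end{equation}
Letting $h\downarrow0$ at Lebesgue points of $t\mapsto\mathcal E(u(t),\chi(t))$, we find
\[
\int_{\R^d}\chi(t_0)\dx\le|\supp u(t_0)|\qquad\text{for a.e. }t_0>0 .
\]
Together with iv), this gives $\chi=\one_{K_u}$ almost everywhere. The proof of Theorem~\ref{theo:selection} is complete.\qed

\section{The free boundary condition}\label{sec:weak}

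We now show that the solutions of Theorem~\ref{theo:selection} solve the sharp-interface problem. Set $\Psi(p):=A(p)\cdot p-\Phi(p)$. For a unit vector $\nu$, the function $\alpha\mapsto\Psi(-\alpha\nu)$ vanishes at $0$ and has derivative at least $\alpha/\Lambda$ for $\alpha>0$. We may therefore define $\alpha(\nu)>0$ and $\sigma(\nu)>0$ by
\begin{equation}\label{eq:sigma}
\Psi\big(-\alpha(\nu)\nu\big)=\tfrac12,\qquad\sigma(\nu):=-A\big(-\alpha(\nu)\nu\big)\cdot\nu .
\end{equation}
These are the slope and the absorption rate of a planar front with outer normal $\nu$. For the heat equation, $\alpha=\sigma=1$.

\begin{definition}[Weak solution to the flame propagation problem]\label{def:weak}
Let $f\in X$. A function $u\in C(\overline Q)$, with $u(t)\in X$ for all $t$ and $\nabla u$ bounded, is a \emph{weak solution} with initial datum $f$ if the following properties hold.
\begin{itemize}
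\item[i)] $u(0)=f$, and the sets $K(t):=\supp u(t)$ satisfy $\int_0^\infty P(K(t))\dt<\infty$.
\item[ii)] For all $\varphi\in C^\infty_c(\overline Q)$,
\begin{equation}\label{eq:weak}
\begin{split}
&\iint u\,\partial_t\varphi-A(\nabla u)\cdot\nabla\varphi\dx\dt+\int_{\R^d}f\varphi(0)\dx\\
&\qquad=\int_0^\infty\!\!\int_{\partial^*K(t)}\sigma(\nu)\,\varphi\dd\Hd\dt .
\end{split}
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}[Existence of weak solutions]\label{theo:weak}
Let $d\ge1$, let $\Phi$ be as in Section~\ref{sec:relaxed}, and let $f\in X$. Then $u(t):=\T_tf$ has the following properties.
\begin{enumerate}
\item[(i)] It is a weak solution with initial datum $f$, in the sense of Definition~\ref{def:weak}.
\item[(ii)] For almost every $t>0$ and $\Hd$-almost every $x_0\in\partial^*K(t)$, with normal $\nu$,
\[
u(x,t)=\alpha(\nu)\big((x_0-x)\cdot\nu\big)_++o(|x-x_0|)\qquad\text{as }x\to x_0 .
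\]
\item[(iii)] If $\Phi(p)=\frac12|p|^2$, then $|K(t)\setminus\{u(t)>0\}|=0$ for almost every $t>0$. In particular, $u$ solves~\eqref{eq:CV}.
\end{enumerate}
\end{theorem}

\begin{remark}
By Theorem~\ref{theo:selection}, these weak solutions are ordered as their data are. They also satisfy~\eqref{eq:inner}, and~\eqref{eq:local} between any two times, with $\chi=\one_{K_u}$.
\end{remark}

\begin{remark}
We do not claim that every limit of~\eqref{eq:eps} is a weak solution. The selection uses Zorn's lemma, and we do not prove that $\T$ is unique. For general $\Phi$, we leave open whether $u(t)$ can vanish on a subset of $K(t)$ of positive measure. By~\eqref{eq:weak}, no heat is absorbed outside $\partial^*K(t)$ in any case.
\end{remark}

\subsection{Concentration on the reduced boundary}\label{sec:concentration}
Let $f\in X_{L,R}$. Testing~\eqref{eq:mu} with functions of $t$ alone gives $\mu(Q)\le\int f\dx$. Since $\chi=\one_{K_u}$ and $|\nabla\chi|\le2L\mu$, we obtain
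\[
\int_0^\infty P(K(t))\dt\le2L\int_{\R^d}f\dx .
\]
Thus $F=K_u$ is admissible in~\eqref{eq:flux}. Outside $K_u$ we have $u=0$, so $\nabla u$ and $\partial_tu$ vanish there almost everywhere. By~\eqref{eq:mu}, the left-hand side of~\eqref{eq:flux} is therefore $|\int\varphi\dd\mu|$. It follows that
\begin{equation}\label{eq:m}
\mu=m\,\Hd\llcorner\partial^*K(t)\dt\qquad\text{for a Borel function }0\le m\le\Lambda L .
\end{equation}

\subsection{Identification of the density}\label{sec:density}
In this section we prove items (i) and (ii) of Theorem~\ref{theo:weak}. Blowing up at the reduced boundary is a classical device of Alt and Caffarelli~\cite{AC}.

\begin{proof}[Proof of Theorem~\ref{theo:weak}(i)--(ii)]
We test~\eqref{eq:mu} and~\eqref{eq:inner} with products of functions of $t$ and functions of $x$, the latter from a countable dense set. For almost every $t$, we find that $K(t)$ has finite perimeter, $\partial_tu(t)\in L^2(\R^d)$, and
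\begin{equation}\label{eq:slice}
\dv A(\nabla u)=\partial_tu+m\,\Hd\llcorner\partial^*K(t),\qquad\dv\mathbb T=-\partial_tu\,\nabla u
\end{equation}
in the sense of distributions on $\R^d$. Fix such a time. By (B5), $\Hd$-almost every $x_0\in\partial^*K(t)$ is a Lebesgue point of $m(t)$ with respect to $\Hd\llcorner\partial^*K(t)$ and satisfies
\begin{equation}\label{eq:small}
r^{1-d}\int_{B_r(x_0)}|\partial_tu(t)|\dx\to0\qquad\text{as }r\downarrow0 .
\end{equation}
Fix such a point, let $\nu$ be the normal there, and set $m_0:=m(x_0,t)$.

\smallskip\noindent\emph{Step 1 (Blow-up).} The set $K(t)$ has density $\frac12$ at $x_0$, and $u(t)$ vanishes outside it. Hence $u(x_0,t)=0$, and the functions
\[
u_r(y):=\frac{u(x_0+ry,t)}{r}
\]
converge locally uniformly, along a subsequence, to a Lipschitz function $U\ge0$. The sets $(K(t)-x_0)/r$ converge to $\{y\cdot\nu<0\}$, so $U=0$ on $\{y\cdot\nu\ge0\}$.

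By~\eqref{eq:slice}, \eqref{eq:small} and (B5), the distributions $\dv A(\nabla u_r)$ are locally bounded measures which converge to $m_0\Hd\llcorner\nu^\perp$. Testing with $\zeta(u_r-U)$, as in the proof of Lemma~\ref{lem:compact}, shows that $\nabla u_r\to\nabla U$ in $L^2_{\rm loc}$. Both equations in~\eqref{eq:slice} then pass to the limit, and we obtain
\begin{align}
\dv A(\nabla U)&=m_0\,\Hd\llcorner\nu^\perp,\label{eq:blow1}\\
\dv\Big(\big(\Phi(\nabla U)+\tfrac12\one_{\{y\cdot\nu<0\}}\big)\operatorname{Id}-\nabla U\otimes A(\nabla U)\Big)&=0 .\label{eq:blow2}
\end{align}

\smallskip\noindent\emph{Step 2 (The limit is one-dimensional).} Let $z\perp\nu$ and $w:=U(\cdot+z)-U$. The right-hand side of~\eqref{eq:blow1} is invariant under translation by $z$. Hence
\[
\dv(a\nabla w)=0\ \text{ in }\R^d,\qquad a:=\int_0^1D^2\Phi(\nabla U+s\nabla w)\dd s .
\]
The matrix $a$ is bounded and uniformly elliptic, and $|w|\le L|z|$. By (B3), $w$ is constant. It vanishes on a half-space, so $w=0$.

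Thus $U(y)=h(-y\cdot\nu)$ with $h=0$ on $(-\infty,0]$, and~\eqref{eq:blow1} becomes
\[
-A(-h'\nu)\cdot\nu=m_0\qquad\text{a.e. on }(0,\infty).
\]
The left-hand side is strictly increasing in $h'$. Therefore $h'$ equals a constant $\alpha\ge0$ on $(0,\infty)$.

\smallskip\noindent\emph{Step 3 (The slope).} Let $p:=-\alpha\nu$. Testing~\eqref{eq:blow2} with $\zeta\nu$, where $\zeta\in C^1_c(\R^d)$, gives
\[
\Big(\Phi(p)+\tfrac12-A(p)\cdot p\Big)\int_{\nu^\perp}\zeta\dd\Hd=0 .
\]
Hence $\Psi(p)=\frac12$. By~\eqref{eq:sigma}, $\alpha=\alpha(\nu)$ and $m_0=\sigma(\nu)$. The limit $U$ does not depend on the subsequence, which proves (ii).

We insert $m=\sigma(\nu)$ into~\eqref{eq:m} and~\eqref{eq:mu}. Since $\mu$ is finite and $\partial_tu\in L^2(Q)$, a cutoff in time extends~\eqref{eq:mu} to all $\varphi\in C_c^\infty(\overline Q)$. An integration by parts in $t$ gives~\eqref{eq:weak}, which proves (i).
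\end{proof}

\subsection{The heat equation}\label{sec:heat}
In this section $\Phi(p)=\frac12|p|^2$, and we prove item (iii) of Theorem~\ref{theo:weak}. We use the monotonicity formula of Weiss~\cite{Weiss}, and a version with Gaussian weights, as in Poon~\cite{Poon}, of the frequency formula of~\cite{VW,KW}. We derive both from~\eqref{eq:inner} and~\eqref{eq:local}.

\begin{proof}[Proof of Theorem~\ref{theo:weak}(iii)]
Suppose that $K_0:=K_u\cap\{u=0\}$ has positive measure. By Lebesgue's differentiation theorem for the parabolic metric, there is $(x_0,t_0)\in K_0$ such that
\begin{equation}\label{eq:density}
\frac{|C_r\setminus K_0|}{|C_r|}\to0\quad\text{as }r\downarrow0,\qquad C_r:=B_r(x_0)\times(t_0-r^2,t_0).
\end{equation}
For $t=t_0-s$ with $0<s<t_0$, let $G:=(4\pi s)^{-d/2}\exp(-|x-x_0|^2/4s)$ and
\[
H(s):=\int u^2G\dx,\qquad D(s):=s\int|\nabla u|^2G\dx,\qquad V(s):=s\int(1-\chi)G\dx .
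\]
We also set $Y:=D-V$ and $Z:=\partial_tu+\nabla u\cdot\nabla G/G$. Primes denote derivatives in $s$.

\smallskip\noindent\emph{Step 1 (Vanishing of infinite order).} Since $\mu\ge0$, the function $u$ is subcaloric. By (B4),
\[
\sup_{C_{r/2}}u\le C\,\frac{|C_r\setminus K_0|}{|C_r|}\,\sup_{C_r}u .
\]
We iterate this inequality, using~\eqref{eq:density} and the boundedness of $u$. For every $n$, we find $u(x,t_0-s)\le c_n(|x-x_0|+\sqrt s)^{n}$, and hence
\begin{equation}\label{eq:infinite}
H(s)\le c_n'\,s^n\qquad\text{for all }s\in(0,t_0).
\end{equation}
On the other hand, $u(t_0)\not\equiv0$ because $x_0\in\supp u(t_0)$. By continuity, there is $s_0\in(0,t_0)$ such that $H>0$ on $(0,s_0]$.

\smallskip\noindent\emph{Step 2 (Differential inequalities).} We have $u\mu=0$. Testing~\eqref{eq:mu} with $uG$ times a function of $t$ gives $\int uZG\dx=-D/s$ for almost every $s$. Since $\partial_tG=-\Delta G$, the Cauchy--Schwarz inequality yields
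\begin{equation}\label{eq:H}
H'=-2\int uZG\dx=\frac{2D}{s},\qquad\int Z^2G\dx\ge\frac{D^2}{s^2H}.
\end{equation}
Let $I:=2\int eG\dx$, so that $sI=Y+s$. We test~\eqref{eq:local} with $\eta(t)G$ and~\eqref{eq:inner} with $\eta(t)\nabla G$, where $0\le\eta\in C^1_c(0,t_0)$. In the sense of distributions, this gives
\begin{align*}
I'&\ge2\int e\,\Delta G\dx+2\int G|\partial_tu|^2+\partial_tu\,\nabla u\cdot\nabla G\dx,\\
\int e\,\Delta G\dx&=\int\nabla u\cdot D^2G\,\nabla u+\partial_tu\,\nabla u\cdot\nabla G\dx .
\end{align*}
Since $D^2G=\nabla G\otimes\nabla G/G-\frac{G}{2s}\operatorname{Id}$, we obtain $I'\ge2\int Z^2G\dx-D/s^2$. By~\eqref{eq:H},
\begin{equation}\label{eq:Y}
Y'\ge-\frac Vs+\frac{2D^2}{sH}\qquad\text{on }(0,s_0).
\end{equation}
In particular $Y$ is locally of bounded variation, and we work with its right-continuous representative.

\smallskip\noindent\emph{Step 3 (Lower bound for the frequency).} From~\eqref{eq:H} and~\eqref{eq:Y} we obtain
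\[
\Big(\frac{Y-H/2}{s}\Big)'\ge\frac{2}{s^2H}\Big(D-\frac H2\Big)^2\ge0 .
\]
The monotone quantity on the left is at least $-V/s-H/(2s)$ almost everywhere. By~\eqref{eq:infinite}, $H/s\to0$. Since $\chi=1$ on $K_0$, property~\eqref{eq:density} and the decay of $G$ show that the average of $V/s$ over $(r^2/2,r^2)$ tends to $0$ as $r\downarrow0$. Hence the monotone quantity has a nonnegative limit at $s=0$, and
\[
N:=\frac YH\ge\frac12\qquad\text{on }(0,s_0).
\]

\smallskip\noindent\emph{Step 4 (Vanishing of finite order).} We have $V\ge0$ and $D/H=N+V/H\ge\frac12+V/H$. Using~\eqref{eq:H} and~\eqref{eq:Y} again, we find
\[
N'\ge\frac{V}{sH}\Big(\frac{2D}{H}-1\Big)\ge\frac2s\Big(\frac VH\Big)^2 .
\]
Fix $s_1\in(0,s_0)$. It follows that $\frac12\le N\le N(s_1)$ on $(0,s_1)$, and that $\int_0^{s_1}(V/H)^2\,\mathrm ds/s<\infty$. Moreover,
\[
(\log H)'=\frac2s\Big(N+\frac VH\Big)\le\frac{2N(s_1)+1}{s}+\frac1s\Big(\frac VH\Big)^2 .
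\]
Integrating, we obtain $H(s)\ge c\,s^{2N(s_1)+1}$ on $(0,s_1)$ for some $c>0$. This contradicts~\eqref{eq:infinite}.

Therefore $|K_0|=0$. For almost every $t$, the sets $K(t)$ and $\{u(t)>0\}$ then have the same reduced boundary, and~\eqref{eq:weak} becomes~\eqref{eq:CV}.
\end{proof}

\appendix

\section{Uniform bounds for the diffuse model}\label{app:A}

The gradient bound follows from Bernstein's method, which was used for the heat equation in~\cite{CV}. We prepare the data so that the Lipschitz constant does not increase. This is needed because the number of restarts is unbounded.

\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
Let $\gamma\in C^\infty([0,\infty))$ be nonincreasing, positive on $[0,1]$, zero on $[2,\infty)$, and at most $1/(16\Lambda^4)$. Define $g$ by $g''=-\gamma$ and $g=0$ on $[2,\infty)$. Then
\begin{equation}\label{eq:g}
g\le0,\qquad0\le g'\le2\gamma,\qquad4\Lambda^4(g')^2\le\gamma .
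\end{equation}
Let $\vartheta$ solve $\vartheta'=\exp(g(\vartheta)/2)$ with $\vartheta(0)=0$, and set
\[
f^\eps:=\eps\,\vartheta\Big(\frac{f*\rho_\eps}{\eps}\Big).
\]
We have $0<\vartheta'\le1$, and $\vartheta'(s)=1$ for large $s$. Together with the fact that $\nabla f=0$ almost everywhere on $\{f=0\}$, this gives (a). For $f\in X_{L,R}$, we also have
\begin{equation}\label{eq:prepared}
|\nabla f^\eps|^2\le L^2\exp\big(g(f^\eps/\eps)\big).
\end{equation}

For a unit vector $\omega$, the function $\eps\,b((R+\eps-x\cdot\omega)/\eps)$ is a stationary supersolution of~\eqref{eq:eps}, since $\Lambda b''=\beta(b)\ge0$. It lies above $\kappa(R+\eps-x\cdot\omega)_+\ge f^\eps$. Comparison with these functions and with $0$ gives the second bound in~\eqref{eq:bounds}. In particular $u^\eps\to0$ as $|x|\to\infty$. Since the second derivatives are bounded, also $\nabla u^\eps\to0$, uniformly on bounded time intervals.

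For the gradient bound, consider $u(x,t):=u^\eps(\eps x,\eps^2t)/\eps$, which solves~\eqref{eq:eps} with $\eps=1$. Subscripts on $u$, $w$ and $\Phi$ denote partial derivatives. With $w:=|\nabla u|^2$ and $a_{ij}:=\Phi_{ij}(\nabla u)$, we have
\[
\partial_tw-a_{ij}w_{ij}=-2a_{ij}u_{ki}u_{kj}+\Phi_{ijl}(\nabla u)u_{ij}w_l-2\beta'(u)w .
\]
Fix $\delta,\tau>0$. Unless $w\equiv0$, the function $w\exp(-g(u)-\delta t)$ attains a positive maximum on $\R^d\times[0,\tau]$. If this happens at $t=0$, the maximum is at most $L^2$ by~\eqref{eq:prepared}. Otherwise, at the maximum point we have $\nabla w=wg'(u)\nabla u$ and
\begin{align*}
\delta&\le(\partial_t-a_{ij}\partial_{ij})\big(\log w-g(u)\big)\\
&=-\frac{2a_{ij}u_{ki}u_{kj}}{w}+g'\Phi_{ijl}u_{ij}u_l+\big(g''+(g')^2\big)a_{ij}u_iu_j-2\beta'+g'\beta\\
&\le-\frac{2|D^2u|^2}{\Lambda w}+\Lambda g'|D^2u|+\Big(\Lambda(g')^2-\frac\gamma\Lambda\Big)w+2|\beta'|+g'\beta\\
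&\le-\frac{\gamma}{2\Lambda}\,w+2|\beta'|+g'\beta .
\end{align*}
Here we used~\eqref{eq:Phi}, Young's inequality and~\eqref{eq:g}. If $u\ge1$ at this point, the last line is nonpositive, which is impossible. Hence $0\le u<1$ there, and
\[
w\le C_*:=\frac{2\Lambda}{\gamma(1)}\max_{[0,1]}\big(2|\beta'|+g'\beta\big).
\]
Set $L_*^2:=C_*\exp(-g(0))$. For $L\ge L_*$, the maximum is at most $L^2$ in both cases. Since $g\le0$, letting $\delta\downarrow0$ gives $w\le L^2$.
\end{proof}

\section{Technical tools}\label{app:B}

We use the following classical results, with $\Phi$ and $\beta$ as in Section~\ref{sec:relaxed}.

\begin{itemize}
\item[(B1)] For an initial datum in $C^\infty_c(\R^d)$, equation~\eqref{eq:eps} has a unique smooth solution which is bounded, together with all its derivatives, on bounded time intervals. Such solutions obey the comparison principle, both among themselves and with smooth nonnegative supersolutions having bounded first and second derivatives. Continuous weak solutions of $\partial_tv=\dv A(\nabla v)$ with bounded gradient are smooth in the interior. See~\cite[Chapters I and III--V]{LSU}.

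\item[(B2)] Let $w\ge0$ be a continuous weak solution of $\partial_tw=\dv(a\nabla w)$ in an open subset of $\R^{d+1}$, with $a$ bounded and uniformly elliptic. If $w(x_0,t_0)=0$, then $w(\cdot,t_0)=0$ near $x_0$. This follows from the Harnack inequality~\cite{Moser}.

\item[(B3)] For $a$ bounded, measurable and uniformly elliptic, every bounded weak solution of $\dv(a\nabla w)=0$ in $\R^d$ is constant. This follows from~\cite[Theorem 8.22]{GT}.

\item[(B4)] If $u\ge0$ is continuous and $\partial_tu\le\Delta u$ weakly in a backward cylinder $C_r$, then $\sup_{C_{r/2}}u\le C(d)\,|C_r|^{-1}\iint_{C_r}u$. See~\cite{Moser,Lieberman}.

\item[(B5)] Let $E$ have finite perimeter and let $x_0\in\partial^*E$. As $r\downarrow0$, the sets $(E-x_0)/r$ converge in $L^1_{\rm loc}$ to $\{y\cdot\nu<0\}$, and their perimeter measures converge weakly-$*$ to $\Hd\llcorner\nu^\perp$. If $h\in L^1_{\rm loc}(\R^d)$, then $r^{1-d}\int_{B_r(x)}|h|\to0$ for $\Hd$-almost every $x$. See~\cite[Chapters 2 and 5]{EG}.
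\end{itemize}

\begin{thebibliography}{99}
\bibitem{Luckhaus} S.~Luckhaus. Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. \emph{European J. Appl. Math.}, 1, 1990.
\end{thebibliography}

\end{document}
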